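\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\uconf}{\mathrm{UConf}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tp}{top}

\title{The optimal stable range for the universal degree $d$ hypersurface in $\PP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Banerjee computed the rational cohomology of the universal smooth hypersurface of degree $d$ in $\PP^n$ in degrees below $(d-1)/2$. For $n\ge2$ and $d$ large, we show that his answer is correct below degree $3nd-6n-6$ if $d$ is even, and below degree $3nd-5n-8$ if $d$ is odd, and that it fails in exactly that degree. The first unstable classes come from plane cubic curves.
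\end{abstract}
\maketitle

\section{Introduction}

Write $V_{d,n}$ for the space of complex forms of degree $d$ in $n+1$ variables, and $X_{d,n}\subseteq V_{d,n}$ for the open set of nonsingular forms. Put
$$X^*_{d,n}=\{(f,p)\in X_{d,n}\times\PP^n\mid f(p)=0\},\qquad U^*_{d,n}=X^*_{d,n}/\CC^*.$$
Thus $U^*_{d,n}$ is the \emph{universal smooth hypersurface}. We use rational cohomology throughout. For $d\ge4n+1$, Banerjee \cite{B1} constructs an embedding of graded algebras
$$\phi:H^*(\mathrm{PGL}_{n+1}(\CC))\otimes\QQ[x]/(x^n)\hookrightarrow H^*(U^*_{d,n}),$$
which sends $x$ to the first Chern class of the fibrewise canonical bundle. He proves that $\phi$ is surjective in degrees below $\frac{d-1}2$. We find the degree in which surjectivity first fails. Set
$$\beta=\begin{cases}3nd-6n-6&\text{if $d$ is even,}\\ 3nd-5n-8&\text{if $d$ is odd.}\end{cases}$$

\begin{thm}\label{m1}
For every $n\ge2$ there is a $d_0(n)$ such that the following hold for $d\ge d_0(n)$.
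\begin{enumerate}
\item The map $\phi$ is surjective in all degrees less than $\beta$.
\item The map $\phi$ is not surjective in degree $\beta$.
\end{enumerate}
\end{thm}

For plane curves, $\beta=6d-18$. There are parallel statements for $X^*_{d,n}$, for the moduli space $M^*_{d,n}=X^*_{d,n}/\GL_{n+1}(\CC)$, and for $X_{d,n}$.

\begin{thm}\label{main}
Let $n\ge2$ and $d\ge d_0(n)$.
\begin{enumerate}
\item The embeddings
$$H^*(\GL_{n+1}(\CC))\otimes\QQ[x]/(x^n)\hookrightarrow H^*(X^*_{d,n}),\qquad \QQ[x]/(x^n)\hookrightarrow H^*(M^*_{d,n})$$
of \cite{B1} are surjective in degrees less than $\beta$, but not in degree $\beta$.
\item An orbit map induces $H^i(X_{d,n})\cong H^i(\GL_{n+1}(\CC))$ for $i<\beta$. This fails for $i=\beta$ if $d\not\equiv1\pmod 4$.
\end{enumerate}
\end{thm}

By \cite{PS}, as applied in \cite{B1}, the cohomology of $X^*_{d,n}$ (resp.\ $U^*_{d,n}$) is that of $M^*_{d,n}$ tensored with that of $\GL_{n+1}(\CC)$ (resp.\ $\mathrm{PGL}_{n+1}(\CC)$). So Theorem \ref{m1} is equivalent to Theorem \ref{main}(1).

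We do not compute $d_0(n)$. Some lower bound on $d$ is necessary, since the universal cubic surface has only stable cohomology \cite{D}. We also leave open whether the range in Theorem \ref{main}(2) is sharp when $d\equiv1\pmod4$.

\smallskip\noindent\textbf{Nature of the unstable cohomology.}
Suppose that $4\nmid d$, and let $k_1$ be the largest odd integer not exceeding $\lceil 3d/2\rceil$. We show that $H^\beta(X^*_{d,n})$ has as a subquotient a Tate twist of the Hodge structure of cusp forms of level one and weight $k_1+1$. In particular its dimension grows with $d$. If $4\mid d$, we find a Tate class coming from triangles. For $(d,n)=(4,2)$, which is outside our range, the formulas for this class give degree $6$ and weight $12$. These are the invariants of Looijenga's class on the moduli space of plane quartics \cite{Lo}.

Tommasi \cite{T} proved the isomorphism in Theorem \ref{main}(2) for $i<\frac{d+1}2$, and remarked that this bound is not optimal. Stability was extended to other ambient varieties in \cite{A,DH} and to several marked points in \cite{AD}, without a better slope in $d$. The closest work to ours is Banerjee's \cite{B2}. It states without proof that the range $i\le nd/2$ can be reached for $X_{d,n}$, and asks for the optimal range and the first unstable class. It also finds the leading error term for $X_{d,n}$ in the Grothendieck ring of varieties. The idea that plane cubics and modular forms govern the failure of stability is due to that paper.

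An earlier talk \cite{B3} conjectured that the optimal range for $X_{d,n}$ is $2nd-O(1)$, and announced this for $n=2$ as work in progress. Theorem \ref{main} shows that the true range is larger.

\smallskip\noindent\textbf{Method of proof.}
We use Vassiliev's method \cite{V}, in the alternating form of \cite{OB,DH}. The ranges proved so far end where singular points stop imposing independent conditions on $V_{d,n}$. To go further, we dualize and study the linear relations among these conditions. Each relation lives on a curve of bounded degree, as in the Cayley--Bacharach theorem of \cite{B2}.

Lines and conics contribute nothing, by a vanishing that goes back to \cite{V}. A curve of degree $e$ contributes only in degrees at least $ned-O(1)$. This rests on a vanishing theorem for the fibres of Abel--Jacobi maps, a topological form of square-root cancellation for the M\"obius function (compare Sawin \cite{Sw}). What remains is an exact computation on plane cubics. As in \cite{B1}, we also obtain a statement with twisted coefficients.

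\begin{cor}\label{twisted}
Let $n\ge2$ and $d\ge d_0(n)$. Let $\mathcal V$ be the local system on $X_{d,n}$ formed by the primitive middle cohomology of the hypersurfaces. Then $H^j(X_{d,n};\mathcal V)=0$ for $j<\beta-n+1$.
\end{cor}

\section{Conditions imposed by double points}

From now on $n\ge2$ is fixed and $d$ is large. Put $V=V_{d,n}$, $D=\dim V$, $N=3nd$ and $e_0=25n^2$. A quantity is \emph{bounded}, or $O(1)$, if it is bounded in terms of $n$. The symbol $[\,\cdot\,]$ is $1$ if the statement inside it holds and $0$ otherwise.

A \emph{curve} is a reduced closed subscheme of $\PP^n$ of pure dimension one, possibly empty. The letter $\Gamma$ denotes an irreducible curve, and $e_\Gamma$ is its degree. Curves of bounded degree form a bounded family. So their numerical invariants are bounded, as are the regularities of the sheaves that we build from them.

\begin{lem}\label{interp}
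Let $C$ be a curve of bounded degree. There is a bounded $a$ such that a finite set $A\subseteq C$ imposes independent conditions on forms of degree $l\ge a$ whenever $|A\cap\Gamma|\le e_\Gamma(l-a)$ for all components $\Gamma$ of $C$.
\end{lem}
\begin{proof}
The ideal of $A$ in $\OO_C$ contains, with finite colength, the pushforward of a line bundle on the normalization whose degree on $\Gamma$ is at least $-|A\cap\Gamma|-O(1)$. If $a$ is large, the $l$th twist of this bundle has no $H^1$, and forms of degree $l$ surject onto $H^0(\OO_C(l))$.
\end{proof}

Projection to a plane shows that a surface imposes at least $l^2/2$ conditions on forms of degree $l$, and that a curve of degree $e$ imposes at least $\min(e,l)\,l/2$.

\begin{lem}\label{sep}
Let $A\subseteq\PP^n$ have at most $N+1$ points. There is a curve $C$ of degree at most $e_0$ such that, for every $x\in A- C$, some form of degree at most $d/4$ vanishes on $(A\cup C)- x$ but not at $x$.
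\end{lem}
\begin{proof}
Let $l=\lfloor d/4n\rfloor$. Let $\mathfrak a$ be the ideal sheaf generated by the forms of degree $l$ through $A$, and let $Y$ be its zero set. Then $Y$ imposes at most $|A|$ conditions in degree $l$. So $Y$ is the union of a finite set and a curve $C$ of degree at most $2|A|/l\le e_0$.

The multiplier ideal $\cJ(\mathfrak a^n)$ is trivial off $Y$, and it lies in $\cJ(\mathfrak m_y^n)=\mathfrak m_y$ for $y\in Y$. Since $\mathfrak a(l)$ is globally generated, Nadel vanishing \cite[\S9.4]{La} gives $H^1(\cJ(\mathfrak a^n)(nl))=0$. Now lift a section of $(\OO/\cJ(\mathfrak a^n))(nl)$ that is a generator at the isolated point $x$ and is zero elsewhere.
\end{proof}

We treat the cases with and without a marked point together. Let $\epsilon\in\{0,1\}$ and $P_k=\uconf_k(\PP^n)\times(\PP^n)^\epsilon$, where $\uconf_k$ is the unordered configuration space. We write points of $P_k$ as $(S,p)$. If $\epsilon=0$, every mention of $p$ is to be ignored. Let $2S$ be the scheme defined by $I_S^2$, and let $\mathcal A$ be the vector bundle on $P_k$ with fibre $H^0(\OO_{2S}(d))\oplus\OO(d)|_p$. It has rank $(n+1)k+\epsilon$.

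A \emph{relation} is an element $\lambda\in\mathcal A^\vee$ that kills the image of $V$. It defines a functional on $H^0(\OO_{2S\cup p}(d))$, which is a sum of local terms $\lambda_x$. Its \emph{support} is the set of $x$ with $\lambda_x\ne0$. If $p\in S$, the relations with empty support form a line.

\begin{lem}\label{curve}
Let $k\le N$. The support of a relation $\lambda$ lies on a curve $C(\lambda)$ of degree at most $e_0$, each of whose components $\Gamma$ contains at least $e_\Gamma d/2-O(1)$ points of the support. Every curve of degree at most $e_0$ containing the support contains $C(\lambda)$.
\end{lem}
\begin{proof}
Let $A$ be the support. No form $g$ of degree less than $d/2$ vanishes at all but exactly one point $x$ of $A$, because testing $\lambda$ on multiples of $g^2$ would give $\lambda_x=0$. So $A$ lies on the curve of Lemma \ref{sep}. Let $C(\lambda)$ be a minimal subcurve containing $A$.

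Each component $\Gamma$ has a point $x\in A$ lying on no other component. Some form of bounded degree vanishes on the other components but not at $x$. If $|A\cap\Gamma|\le e_\Gamma(d/2-a')$ with $a'$ a large constant, we can multiply it by a form from Lemma \ref{interp} to get a forbidden $g$. The last assertion follows from B\'ezout's theorem.
\end{proof}

For a curve $C$, let $K_C$ be the space of relations supported on $C$, and let $K_C^\circ$ be the set of those with $C(\lambda)=C$. If $\deg C\le e_0$, then $K_C^\circ$ is the complement in $K_C$ of the $K_{C'}$ for the proper subcurves $C'$. Every intersection of these subspaces is again some $K_{C'}$. Let $W_C$ be the part of $2S\cup p$ supported on $C$, and let $r_C$ be the number of conditions it imposes on $V$. Then
\begin{equation}\label{dimK}
\dim K_C=(n+1)|S\cap C|+[p\in C\cup S]-r_C.
\end{equation}

Fix $p$, a curve $C$ of bounded degree, and a set $\Sigma\supseteq\Sing C\cup p$ of bounded size. Fix also $S\cap\Sigma$ and the numbers $k_\Gamma=|S\cap\Gamma^\circ|$, where $\Gamma^\circ=\Gamma-\Sigma$. Call a component $\Gamma$ \emph{full} if $k_\Gamma>0.97e_\Gamma d$. Let $C_2$ be the union of the full components and $C_1$ the union of the others, and put $S_i=(S\cap C_i)-\Sigma$.

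\begin{lem}\label{rank}
With these data fixed:
\begin{enumerate}
\item $r_C$ depends only on the class of $\OO_C(2S_1+S_2)$ in $\Pic C$;
\item if $k_\Gamma\le e_\Gamma d$ for all $\Gamma$, then $\dim K_C\le\sum_\Gamma\max(2k_\Gamma-e_\Gamma d,0)+O(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $W=W_C$. Let $\cJ$ be the ideal sheaf of functions vanishing on $C_2$ and on the part of $W$ supported on $\Sigma$. Let $\cJ'\subseteq\cJ$ consist of those that also vanish on $C_1$ and are singular along $C_2$. These sheaves lie in a bounded family. The quotient $\mathcal Q=\cJ/\cJ'$ is an $\OO_C$-module. Away from $\Sigma$ it is the structure sheaf on $C_1$ and the conormal bundle on $C_2$. There is an exact sequence
$$0\to I_W\cap\cJ'\to I_W\cap\cJ\to\mathcal Q(-2S_1-S_2)\to0 .$$

By B\'ezout's theorem, a form of degree $d$ vanishing on $W$ vanishes on $C_2$. So $H^0(I_W(d))=H^0((I_W\cap\cJ)(d))$. The sheaf $I_W\cap\cJ'$ is the kernel of the map from $\cJ'$ to its fibres at the points of $S_1$, each of which has dimension $n-1$. A bounded twist of $\cJ'$ is globally generated, so by Lemma \ref{interp} the space $H^0(\cJ'(d))$ surjects onto the sum of these fibres. Hence $H^1((I_W\cap\cJ')(d))=0$, and
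$$D-r_C=h^0(\cJ'(d))-(n-1)|S_1|+h^0(\mathcal Q(d)(-2S_1-S_2)).$$
This proves (1).

For (2), we have $D-h^0(\cJ'(d))=(\deg C_1+n\deg C_2)d+O(1)$. Pulling back to the normalization bounds the last term of the display by
$$\sum_{\Gamma\subseteq C_1}\max(e_\Gamma d-2k_\Gamma,0)+(n-1)\sum_{\Gamma\subseteq C_2}(e_\Gamma d-k_\Gamma)+O(1).$$
So $r_C\ge\sum_\Gamma\big(\min(2k_\Gamma,e_\Gamma d)+(n-1)k_\Gamma\big)-O(1)$. Now use \eqref{dimK}.
\end{proof}

Let $B\subseteq V$ be the closure of the set of forms that are singular along a curve of degree at least $3$. Define $B_\infty\subseteq B$ in the same way, using curves of degree greater than $e_0$. For $f\notin B_\infty$, the set $\Sing f$ is the disjoint union of a curve $\Lambda(f)$ and a finite set.

\begin{lem}\label{codim}
The set $B_\infty$ has codimension at least $e_0d/2$. For $t\le N$, the forms $f\in B- B_\infty$ with $\deg\Lambda(f)=e$ and at least $t$ isolated singular points form a set of codimension at least $nd\max(e,3)+t-O(1)$.
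\end{lem}
\begin{proof}
Let $f$ be a general point of an irreducible subvariety $Y\subseteq V$, and let $x$ be a general point of a component of $\Sing f$. By generic smoothness, each $\dot f\in T_fY$ lifts to a deformation of $(f,x)$ along which $x$ stays singular. Differentiating $f(x)=0$ gives $\dot f(x)=0$. So all forms in $T_fY$ vanish on $\Sing f$. This proves the first assertion.

For $3\le e'\le e_0$, consider the pairs $(\Lambda,L)$, where $\Lambda$ is a curve of degree $e'$ and $L$ is the space of forms singular along it. Take the closure of this set in the product of the Chow variety with the Grassmannians of $V$. The closure has bounded dimension. For every $(\Lambda,L)$ in it, the following hold by passing to the limit.
\begin{itemize}
\item The space $L$ has codimension $ne'd+O(1)$, and its members are singular along $\Lambda$.
\item $L\supseteq g^2V_{d-2e',n}$ whenever $g$ is the pullback of the equation of the image of $\Lambda$ under a projection to $\PP^2$ whose centre misses $\Lambda$.
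\end{itemize}
Each $f$ in the statement lies in such an $L$ with $e'\ge\max(e,3)$.

Let $A$ be a set of $t$ isolated singular points of some $f\in L$. It misses $\Lambda$, so we can choose $g$ with no zero in $A$. By B\'ezout's theorem, $|A\cap\Gamma|\le e_\Gamma d$ for all $\Gamma$. By Lemmas \ref{interp} and \ref{sep}, $A$ imposes $t-O(1)$ conditions on $V_{d-2e',n}$, and hence on $L$. By the first paragraph, the forms in $L$ with $t$ isolated singular points have codimension at least $t-O(1)$ in $L$.
\end{proof}

\section{Interlude: the sign local system on curves}

For a variety $Y$ over a configuration space, $H_c^*(Y)$ will mean compactly supported cohomology with coefficients in the sign local system. Let $\tp(Y)$ be the largest degree in which it is nonzero. We call $Y$ \emph{acyclic} if it is zero. For $Y'\subseteq Y$ closed, and for a map $Y\to P$, we have
\begin{gather*}
\tp(Y)\le\max(\tp(Y'),\tp(Y- Y')),\qquad \tp(Y- Y')\le\max(\tp(Y),\tp(Y')+1),\\
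\tp(Y)\le2\dim P+\max_{y\in P}\tp(Y_y).
\end{gather*}
We use these rules without comment. Exact sequences and Leray spectral sequences respect mixed Hodge structures \cite{De,Sa}.

The diagonals of $Y^m$ do not contribute to the sign-isotypic part of its cohomology. Hence
\begin{equation}\label{conf}
\bigoplus_mH_c^*(\uconf_mY)={\textstyle\bigwedge^*}H_c^{\rm even}(Y;\QQ)\otimes\Sym^*H_c^{\rm odd}(Y;\QQ).
\end{equation}
So $\uconf_m\mathbb A^1$ and $\uconf_m\PP^1$ are acyclic for $m\ge3$. For a smooth connected curve $Y$ we have $\tp(\uconf_mY)\le m+1$. This bound persists if we twist by a rank one local system on $Y$, and it drops to $m$ if that system is nontrivial.

\begin{lem}\label{perv}
Let $G$ be a connected commutative algebraic group. For $1\le l\le c$, let $a_l:Y_l\to G$ be a morphism from a smooth connected curve, and suppose that for each $l$ the differences $a_l(x)-a_l(y)$ generate $G$. Then each fibre $Y$ of the sum map $\prod_l\uconf_{m_l}Y_l\to G$ satisfies
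$$\tp(Y)\le m+\max(0,c-2\dim G),\qquad\text{where }m=\textstyle\sum_l m_l.$$
\end{lem}
\begin{proof}
Let $\sigma:\prod Y_l^{m_l}\to G$ be the sum map, and put $\mathcal K=R\sigma_!\CC[m]$. We claim that the perverse cohomology sheaves ${}^pH^j\mathcal K$ with $j>0$ are shifted local systems. This is clear if $m=0$.

Adding a point of $Y_l$ replaces $\mathcal K$ by $\mathcal K'=Ru_!v^*\mathcal K[1]$. Here $u,v:Y_l\times G\to G$ are given by $u(x,g)=a_l(x)+g$ and $v(x,g)=g$. Both maps are trivial bundles with fibre $Y_l$. So if $\mathcal K$ has locally constant cohomology, then so does $\mathcal K'$.

Suppose instead that $\mathcal K$ lies in perverse degrees $\le0$. Then $\mathcal K'$ lies in perverse degrees $\le1$. Put $Q={}^pH^1\mathcal K'$. By \cite[4.2.4--4.2.6]{BBD}, $u^*Q[1]$ is a quotient of $v^*({}^pH^0\mathcal K)[1]$, and every such quotient is a pullback along $v$. So the translates of $Q$ by the points $a_l(x)$ are all isomorphic. The dense open set on which $Q$ is locally constant is therefore invariant under $G$, and equals $G$. The claim follows by induction from the perverse truncation triangle of $\mathcal K$.

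Let $\mathcal K^{\rm sgn}$ be the sign-isotypic summand, and let $j$ be its top perverse degree. Suppose that $j>0$. As $\pi_1G$ is abelian, the top local system has a quotient $\chi$ of rank one. Then $H_c^{j+\dim G}(G,\mathcal K^{\rm sgn}\otimes\chi^{-1})\neq0$. Now $\sigma^*\chi$ is the exterior product of the $a_l^*\chi$, so the bound following \eqref{conf} gives $j+\dim G\le c$. Thus the positive perverse degrees contribute to the stalks only in degrees at most $c-2\dim G$. The other perverse degrees contribute only in degrees at most $0$.
\end{proof}

\begin{lem}\label{group}
Let $G$ be a connected algebraic group of dimension one, and let $m\ge2$. A fibre of the sum map $\uconf_mG\to G$ has cohomology only in degree $m-1$. If $G$ is an elliptic curve, this cohomology is $\Sym^{m-1}H^1(G)$, and it is the isomorphic image of $H_c^{m-1}(\uconf_mG)$. Otherwise it has weight zero.
\end{lem}
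\begin{proof}
The fibres of $G^m\to G$ are equivariantly isomorphic to the kernel $G'$, and $G\times G'\to G^m$ is an equivariant isogeny. So $H_c^*(\uconf_mG)$ is the tensor product of $H_c^*(G;\QQ)$ with the cohomology of a fibre. Compare this with \eqref{conf}.
\end{proof}

\begin{lem}\label{arr}
Let $\mathcal K^\circ$ be the complement of finitely many proper subbundles in a vector bundle of rank $r$ over $Y$. Suppose that all their intersections have constant rank. Then $\tp(\mathcal K^\circ)=\tp(Y)+2r$, and the top groups agree up to Tate twist. In particular $\mathcal K^\circ$ is acyclic if $Y$ is.
\end{lem}
\begin{proof}
The removed set is stratified by spaces of the same kind of smaller rank. Use induction on $r$ and the Thom isomorphism.
\end{proof}

\section{The spaces $Z_k$ and the Vassiliev method}

Put $X^0=X_{d,n}$ and $X^1=X^*_{d,n}$. Then $X^\epsilon$ is smooth of dimension $D_\epsilon=D+(n-1)\epsilon$. Over $P_k$ we have two varieties,
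$$Z_k=\{(f,S,p)\mid f\text{ vanishes on }2S\cup p\},\qquad R_k=\{(S,p,\lambda)\mid\lambda\text{ is a relation}\}.$$
Let $Z_k'\subseteq Z_k$ be the open set where $f\notin B$. For a subvariety $Y$ of $Z_k$, we say that $H_c^q(Y)$ has \emph{dual degree} $2D_\epsilon-k-q$. For a subvariety $Y$ of $R_k$, we say that $H^j_c(Y)$ has dual degree $(2n+1)k+2n\epsilon-j$.

\begin{prop}\label{ss}
There is a spectral sequence of mixed Hodge structures
$$E_1^{k,q}=H_c^q(Z_k')\ \Longrightarrow\ H_c^{k+q}(X^\epsilon;\QQ)\qquad(k\ge0).$$
The terms of dual degree $i$ compute the dual of $H^i(X^\epsilon)$, and those with $k>i$ vanish at $E_\infty$.
\end{prop}
\begin{proof}
The map $Z_1'\to Z_0'$ is proper, and its image is the complement of $X^\epsilon$. By cohomological descent \cite{De}, its fibre powers $Z^{(k)}$ give a spectral sequence $H_c^q(Z^{(k)};\QQ)\Rightarrow H_c^{k+q}(X^\epsilon;\QQ)$, with $Z^{(0)}=Z_0'$.

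Each row comes from a functor on finite sets. In the category of such functors, $I\mapsto\QQ[I]^{\otimes\bullet}$ and $I\mapsto\bigwedge^\bullet\QQ[I]$ are projective resolutions of the same object. So we may replace each row by its sign-isotypic part, which is $H^q_c(Z'_\bullet)$.

The group $E_1^{k,q}$ has weights at most $q$. Since $H^i(X^\epsilon)$ has weights at most $2i$, its dual $H_c^{k+q}(X^\epsilon;\QQ)$ has weights at least $2D_\epsilon-2i=k+q-i$. This proves the last assertion.
\end{proof}

The next lemma is a form of the Cayley trick.

\begin{lem}\label{dual}
Let $P\subseteq P_k$ be open, and let $a$ be the rank of $\mathcal A$. Then $H_c^q(Z_k|_P)\cong H_c^{q-2D+2a}(R_k|_P)(a-D)$. This isomorphism preserves dual degrees.
\end{lem}
\begin{proof}
Let $T=V\times\mathcal A^\vee|_P$, and let $T_1\subseteq T$ be defined by $\lambda(f)=1$. Then $T_1$ is an affine bundle over $(V\times P)- Z_k$, and also over $\mathcal A^\vee|_P- R_k$. So $H^*(T,T_1)$ is the local cohomology of $V\times P$ along $Z_k$, and also that of $\mathcal A^\vee|_P$ along $R_k$. Apply Poincar\'e duality on these two smooth varieties.
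\end{proof}

The \emph{height} of $Y$ is the least dual degree in which it has cohomology. We call $Y$ \emph{negligible} if its height is at least $(3n+0.01)d-O(1)$. Adding or removing a negligible open or closed subset does not change cohomology in dual degrees at most $\beta+1$. A family of negligible sets over a base of bounded dimension is negligible.

From now on $k\le N$. We say that $S$ \emph{overloads} $\Gamma$ if $|S\cap\Gamma|>e_\Gamma d$. In that case every form singular on $S$ is singular along $\Gamma$. We call $S$ \emph{exceptional} if $n=2$, $k>2.9d$, $S$ overloads no curve, and all but at most $0.01d$ points of $S$ lie on a cubic divisor. Such a cubic is reduced, and each of its components $\Gamma$ contains at least $0.89e_\Gamma d$ points of $S$. We call $S$ \emph{admissible} if it overloads no curve and is not exceptional. By properness of Chow varieties, this is an open condition. Write $Z_k^{\rm adm}$ and $R_k^{\rm adm}$ for the corresponding open sets.

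\begin{lem}\label{remove}
The part of $Z_k'$ where $S$ overloads a curve is acyclic, and $Z_k^{\rm adm}- Z_k'$ is negligible.
\end{lem}
\begin{proof}
Fix $f\notin B$. Then $\deg\Lambda(f)\le2$, and any overloaded curve is a component of $\Lambda(f)$. Filter the fibre over $f$ according to whether the node of $\Lambda(f)$, if there is one, lies in $S$, and then by the numbers of points on the components. Each piece has a factor $\uconf_m\mathbb A^1$ or $\uconf_m\PP^1$ with $m\ge d$. This proves the first assertion.

The part of $Z_k^{\rm adm}$ over $B_\infty$ has height at least $e_0d-(2n+1)N-O(1)$, by Lemma \ref{codim} and a dimension count. So let $f\in B- B_\infty$, put $e=\deg\Lambda(f)$, and let $t$ be the least value of $|S-\Lambda(f)|$ for an admissible $S\subseteq\Sing f$. Then $k-t\le ed$.

We claim that the fibre over $f$ has $\tp\le k-t+O(1)$. Fix $S-\Lambda(f)$. Admissibility then depends only on the numbers of points on the components of $\Lambda(f)$ and on the intersection of $S$ with a fixed finite set. Indeed, only finitely many cubics can make $S$ exceptional, since each of their components either lies in $\Lambda(f)$ or contains at least $0.8d$ points of $S-\Lambda(f)$. So the claim follows from \eqref{conf}.

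By Lemma \ref{codim}, the locus with given $e$ and $t$ has height at least
$$2nd\max(e,3)+t-2(k-t)-O(1).$$
This is at least $4nd-O(1)$ unless $n=2$ and $e=3$. In that case $k\le2.9d$ or $t>0.01d$, so it is at least $6.01d-O(1)$.
\end{proof}

We now cut up $R_k$. Fix an irrational $\tau$ between $0.8d$ and $0.81d$, and call $\Gamma$ \emph{crowded} if $|S\cap\Gamma|>\tau e_\Gamma$. By B\'ezout's theorem, the crowded curves have total degree at most $4n$. A \emph{cell} is specified by
\begin{itemize}
\item curves $C\subseteq C^+$ and a point $p$;
\item the set $S\cap\Sigma$, where $\Sigma=\Sing C^+\cup p$;
\item the numbers $k_\Gamma=|S\cap\Gamma^\circ|$ for the components $\Gamma$ of $C^+$.
\end{itemize}
We require that no component of $C$ be overloaded and that all other components of $C^+$ be crowded. The cell consists of all $(S,p,\lambda)$ with these data and with $C(\lambda)=C$. We put $t=|S- C^+|$. These $t$ points are unconstrained. The \emph{core} of the cell is the subset on which all crowded curves lie in $C^+$.

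\begin{lem}\label{rough}
Let $k>n+2$. A cell is acyclic if $\deg C^+\le2$, or if $C^+$ is a nonplanar curve of degree $3$. Every cell has height at least
$$t+\sum_{\Gamma\subseteq C}\big(2e_\Gamma d+(2n-4)k_\Gamma\big)+\sum_{\Gamma\subseteq C^+,\ \Gamma\not\subseteq C}2nk_\Gamma-O(1).$$
Consequently a cell is negligible unless $C^+=C$ is a plane cubic, $t\le0.01d$, and, when $n\ge3$, no component is full.
\end{lem}
\begin{proof}
If $C^+$ is empty, the cell is a vector bundle over the space of configurations of $k$ or $k-1$ points of $\PP^n- p$. This is acyclic by \eqref{conf}.

In the other listed cases, every subcurve of $C^+$ has $\Pic^0=0$. So all the $K_{C'}$ have constant dimension, by Lemma \ref{rank}. Moreover, some component has $\Gamma^\circ\cong\PP^1$ or $\mathbb A^1$. To see this, note that a reducible $C^+$ has two components that each contain at most one singular point, and $p$ is a smooth point of $C^+$ on at most one of them. Since $k_\Gamma\ge3$, Lemma \ref{arr} shows that the cell is acyclic.

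In general, map the cell to a product of copies of $\Pic C$ by recording $\OO_C(S\cap\Gamma^\circ)$ for each $\Gamma\subseteq C$. The image has bounded dimension, and on each fibre all the $K_{C'}$ have constant dimension. Apply Lemma \ref{perv} to each $\Gamma^\circ$ separately, with the subgroup that it generates, and then apply Lemma \ref{arr}. This gives
$$\tp\le\sum_{\Gamma\subseteq C^+}k_\Gamma+2nt+2\max\dim K_C+O(1).$$
By Lemma \ref{curve}, $k_\Gamma\ge e_\Gamma d/2-O(1)$ for $\Gamma\subseteq C$. So Lemma \ref{rank}(2) gives the stated bound.

In that bound, each term of the first sum is at least $ne_\Gamma d-O(1)$. It is larger by at least $0.9d$ if $n\ge3$ and $\Gamma$ is full. Each term of the second sum is at least $1.6ne_\Gamma d-O(1)$. The last assertion follows.
\end{proof}

\begin{lem}\label{cores}
Let $k>n+2$.
\begin{enumerate}
\item A locally closed union of negligible cores is negligible.
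\item The core of a cell is open in the cell, and its complement is negligible.
\end{enumerate}
\end{lem}
\begin{proof}
The condition $\deg C(\lambda)\le e$ says that the support lies on a cycle of degree $e$, so it is closed. On the locus $\deg C(\lambda)=e$, the map $C(\lambda)$ to the Chow variety has closed graph. We need a similar filtration for the crowded curves. Put
$$\mu(S)=\sum_{\Gamma\text{ crowded}}(|S\cap\Gamma|-\tau e_\Gamma).$$
Let $S$ specialize to $S_0$, and let the sum of its crowded curves specialize to a cycle $\Xi$. If $\Xi$ is reduced, then
$$\mu(S)\le\sum_{\Gamma\subseteq\Xi}(|S_0\cap\Gamma|-\tau e_\Gamma)\le\mu(S_0).$$
As $\tau$ is irrational, equality forces $\Xi$ to be the sum of the crowded curves of $S_0$. If $\Xi$ is not reduced, then $\mu(S)\le\mu(S_0)-\tau+O(1)<\mu(S_0)$. So $\mu$ is upper semicontinuous, and on each level set the sum of the crowded curves is a map with closed graph.

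For (1), filter by $\deg C(\lambda)$ and then by $\mu$. On each piece, record $C(\lambda)$, the crowded curves and $p$. This is a map to a variety of bounded dimension. Each fibre is filtered by $S\cap\Sigma$ and then by the $k_\Gamma$, and the resulting pieces are cores.

For (2), a nonempty core is the locus in its cell where $\mu$ is least, so it is open. Its complement is a union of cores of cells with the same $C$ and a larger $C^+$. Those cells are negligible by Lemma \ref{rough}. By descending induction on $\deg C^+$, so are their cores. Now apply (1).
\end{proof}

Let $R_k^{\rm cub}\subseteq R_k$ be the set where $C(\lambda)$ is a plane cubic with no overloaded component. Let $Z_k^{\rm exc}\subseteq Z_k'$ be the set where $S$ is exceptional.

\begin{prop}\label{reduce}
Let $n+2<k\le N$. In dual degrees at most $\beta+1$, the column $E_1^{k,*}$ is the cohomology of $Z_k^{\rm exc}$ if $n=2$ and $k>2.9d$. Otherwise it is the cohomology of $R_k^{\rm cub}$, with the twist of Lemma \ref{dual}.
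\end{prop}
\begin{proof}
By Lemmas \ref{dual} and \ref{remove}, the admissible part of $Z_k'$ has the cohomology of $R_k^{\rm adm}$ in this range, and the rest has the cohomology of $Z_k^{\rm exc}$. Overloaded curves are crowded, and so are the components of a cubic that makes $S$ exceptional. Hence $R_k^{\rm adm}$ is a union of cores.

If $n=2$ and $k>2.9d$, those cores with $C^+=C$ a cubic have $t>0.01d$. So $R_k^{\rm adm}$ is negligible, by Lemmas \ref{rough} and \ref{cores}.

Otherwise $Z_k^{\rm exc}$ is empty. The same lemmas allow us to discard the part of $R_k^{\rm adm}$ where $C(\lambda)$ is not a plane cubic. What remains is open in $R_k^{\rm cub}$. Its complement is a union of cores with $C^+\ne C$, and so is negligible.
\end{proof}

\section{Computation}

The plane cubics in $\PP^n$ form a family of dimension $b=3n+3$. Put
$$k_0=\lceil 3d/2\rceil,\qquad \iota(m)=(2n-4)m+6d-2b.$$
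Then $\iota$ is nondecreasing and $\iota(k_0)=\beta$. A reduced plane cubic $C$ has one of the following types. Here $\kappa$ is the codimension of the type and $c$ is the number of components.
$$\begin{array}{l|ccc}
&\kappa&c&|\Sing C|\\\hline
\text{smooth}&0&1&0\\
\text{nodal}&1&1&1\\
\text{cuspidal}&2&1&1\\
\text{conic and secant}&2&2&2\\
\text{conic and tangent}&3&2&1\\
\text{triangle}&3&3&3\\
\text{concurrent lines}&4&3&1
\end{array}$$
We have $\omega_C\cong\OO_C$. The group $G=\Pic^0C$ has dimension one, and each component of the smooth locus $C^{\rm sm}$ is a torsor under it. Proper subcurves have $\Pic^0=0$.

Consider a cell with $C^+=C$. Put
$$m=|S\cap C|,\qquad s=|S\cap\Sing C|,\qquad\pi=[p\in C],\qquad\gamma=2\kappa-c-s.$$
The table shows that $\gamma\ge0$ if $C$ is singular. Let $\rho$ be the dimension of the image of $H^0(I_{W_C}(d))$ in $H^0(\OO_C(d))$. Define $\delta\ge0$ by saying that $W_C$ imposes $(n-1)m-s-\delta$ conditions on $H^0(I_C(d))$. Then
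$$r_C=3d+(n-1)m-s-\rho-\delta .$$

Let $\alpha:\prod\uconf_{k_\Gamma}\Gamma^\circ\to\Pic C$ be the map of Lemma \ref{rank}(1). Cut its source into finitely many fibres and their complement, so that all the $K_{C'}$ have constant dimension on each piece. By Lemma \ref{perv}, each piece satisfies
$$\tp\le m-s+c-\eta,$$
where $\eta=0$ in general and $\eta=\min(c,2)$ for a fibre.

Now let $C$ vary in its type, together with $p$ and the $t$ points off $C$. By \eqref{dimK} and Lemma \ref{arr}, such a piece contributes only in cohomological degrees at most
$$(m-s+c-\eta)+2\big((n+1)m+\pi-r_C\big)+2nt+2(b-\kappa)+2\pi+2n(\epsilon-\pi).$$
(If $p\in S- C$, then $K_C$ has one more dimension, but the points off $C$ have $n$ fewer.) So it contributes only in dual degrees at least
\begin{equation}\label{key}
t+\iota(m+\pi)+\gamma+\eta-2\rho-2\delta .
\end{equation}

\begin{prop}\label{cub}
Suppose that $n\ge3$ or $k\le2.9d$. Then $R_k^{\rm cub}$ has height at least $\beta$. It is empty if $k<k_0-\epsilon$.
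\end{prop}
\begin{proof}
We stratify by the type of $C$ and by $\pi$. Steps 1--3 treat the cells with no full component, and Step 4 treats the others.

\smallskip\noindent\emph{Step 1: the relations.}
Let $\cG$ be the ideal of $W_C\cap C$ in $\OO_C$, twisted by $d$. Thus $\rho=h^0(\cG)$. Multiplying the equations of $C$ by forms from Lemma \ref{interp} shows that $\delta=0$. So every relation in $K_C$ kills $I_C\OO_{W_C}$. By Serre duality, $K_C$ modulo the relations with empty support is
$$H^1(\cG)^\vee=\Hom(\cG,\OO_C).$$
Here a homomorphism $u$ corresponds to the relation given by its principal parts along $W_C\cap C$. The elements of $K_C^\circ$ correspond to the $u$ that are nonzero on every component, that is, to the injective $u$.

Suppose that such a $u$ exists. Its cokernel has length
$$\Delta=-\chi(\cG)=2m+s+[p\in C- S]-3d.$$
The sheaf $\cG$ is not invertible at the points of $S\cap\Sing C$, so $\Delta\ge s$. Hence
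\begin{equation}\label{thresh}
2m+[p\in C- S]\ge3d,\qquad\text{and so}\qquad m+\pi\ge k_0 .
\end{equation}
A cubic with a full component carries more than $k_0$ points, by Lemma \ref{curve}. So \eqref{thresh} proves the emptiness assertion.

The map $u$ sends a nonzero section of $\cG$ to a nonzero constant. Therefore $\rho=0$ unless $u$ is an isomorphism. In that case $\rho=1$, $\Delta=s=0$, and $S$ lies in one particular fibre of $\alpha$.

\smallskip\noindent\emph{Step 2: singular cubics.}
If $\rho=0$, then \eqref{key} is at least $\beta+\gamma\ge\beta$. If $\rho=1$, then $\gamma=2\kappa-c\ge1$ and $\eta\ge1$, and again \eqref{key} is at least $\beta$.

\smallskip\noindent\emph{Step 3: smooth cubics.}
Here $\gamma=-1$, so we must gain one degree. Choose a flex as origin. Fix $m$ and $\pi$, and fix whether $p\in S$. Let $Y_C$ be the variety of those $S\cap C$ for which $K_C^\circ\neq\emptyset$, where we let $p$ vary as well if $\pi=1$. We claim that
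\begin{equation}\label{smoothtop}
\tp(Y_C)\le m+1+2\pi-2\rho,
\end{equation}
and that the group in this degree is a sum of copies, possibly none, of $\Sym^{m-1}H^1(C)$. When $\pi=1$, put $S'=(S\cap C)- p$ and $m'=|S'|$. There are three cases.
\begin{itemize}
\item Let $\Delta>0$. Then $Y_C$ is $\uconf_mC$ or $C\times\uconf_{m'}(C-0)$, and we use \eqref{conf}.
\item Let $\Delta=0$ and $\pi=0$. Then $Y_C$ consists of four fibres of the sum map, and we use Lemma \ref{group}.
\item Let $\Delta=0$ and $\pi=1$. Translate $S'$ by $-p$, and let $\sigma$ be the sum of the translated points. The equation of $Y_C$ becomes $3d\,p=-2\sigma$. So $Y_C$ is a covering of $\uconf_{m'}(C-0)$ with group $C[3d]$. Its cohomology is the sum, over the characters $\chi$ of $C[3d]$, of the cohomology of $\uconf_{m'}(C-0)$ twisted by $\chi^{-2}$. It vanishes above degree $m'+1$. In degree $m'+1$ it has one copy of $\Sym^{m'-1}H^1(C)$ for each $\chi$ with $\chi^2=1$.
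\end{itemize}
This proves the claim. The identifications hold in families after passing to a finite cover of the base.

By \eqref{smoothtop}, the bound \eqref{key} holds with $\eta=2\rho$, and it is at least $\beta+t-1$. If $t=0$, the contribution in dual degree $\iota(m+\pi)-1$ is given by the monodromy coinvariants of the top group. These vanish, because a subgroup of finite index in $\mathrm{SL}_2(\mathbb Z)$ has no coinvariants in $\Sym^{m-1}\QQ^2$.

\smallskip\noindent\emph{Step 4: full components.}
By Lemma \ref{rough} we may assume that $n=2$. Then $\iota$ is the constant $\beta$. As $k\le2.9d$, both $C_1$ and $C_2$ are nonempty. Fix $C$ and $p$, and filter according to $C_2$. Replace $K_C^\circ$ by
$$\widehat K=\{\lambda\in K_C\mid C(\lambda)\supseteq C_1\}.$$
This adds only cells with $C^+\neq C(\lambda)$, which are negligible. The set $\widehat K$ is the complement in $K_C$ of subspaces $K_{C'}$ with $C'\supseteq C_2$.

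Let $e=\deg C_2$, let $\Phi_2$ be the equation of $C_2$, and let $S''=S\cap C_2^{\rm sm}$. A form vanishing on $W_{C_2}$ equals $\Phi_2g$, where $g$ vanishes on $S''$. Filter according to whether the node of $C_2$, if any, lies in $S$, and then by the numbers $|S''\cap\Gamma|$.

Suppose that $|S''\cap\Gamma|>e_\Gamma(d-e)$ for some $\Gamma\subseteq C_2$. Then all these forms are singular along $\Gamma$. So the dimensions of the $K_{C'}$ with $C'\supseteq C_2$ do not change as $S''\cap\Gamma$ moves in $\Gamma\cap C_2^{\rm sm}$. This curve is $\PP^1$ or $\mathbb A^1$, so the piece is acyclic. We may therefore assume that
$$\mathcal N=\OO_{C_2}(d-e)(-S'')$$
has nonnegative degree on each component. It is then globally generated and has no $H^1$.

We first bound $\delta$. It equals $h^1(\cL)$, where $\cL=\OO_C(d-3)(-S\cap C^{\rm sm})$. Since $\cL$ has large degree on each component of $C_1$, we have $\delta=h^1(\cL|_{C_2})$. The scheme $C_1\cap C_2$ is a Cartier divisor $\Theta$ of degree $2$ on $C_2$, and $\cL|_{C_2}\cong\mathcal N(-\Theta+S''\cap\Theta)$. As $\mathcal N$ is globally generated, $\delta\le1$, with equality only if $S''\cap\Theta=\emptyset$. For a triangle, or a conic and secant, this means that two nodes are not in $S$, so $\gamma\ge2$. For the other reducible types we always have $\gamma\ge3$. Hence $\gamma\ge2\delta$.

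Next we bound $\rho$. Let $W'$ be the scheme residual to $C_2$ in $W_C$, and let $\cG'$ be the ideal of $W'\cap C$ in $\OO_C$, twisted by $d-e$. If $\Phi_2g$ vanishes on $W_C$, then $g|_C$ is a section of $\cG'$. For $\lambda\in\widehat K$, the functional $g\mapsto\lambda(\Phi_2g)$ is a relation for $W'$, with the same support as $\lambda$ outside $C_2$. The sheaf $I_C\OO_{W'}$ is supported on $S\cap C_1$, so by Lemma \ref{interp} this relation kills it.

As in Step 1, we obtain $u:\cG'\to\OO_C$, nonzero on each component of $C_1$. If $u$ is not an isomorphism, it kills all global sections. These then vanish on $C_1$, and so $\rho=0$. If $u$ is an isomorphism, then $\rho\le1$ and $S$ lies in one particular fibre of $\alpha$, where $\eta=2$. In both cases $\eta\ge2\rho$. So \eqref{key} is at least $\beta$.
\end{proof}

\begin{prop}\label{exc}
Let $n=2$ and $k>2.9d$. Then $Z_k^{\rm exc}$ has height at least $\beta$.
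\end{prop}
\begin{proof}
An exceptional $S$ determines its cubic $C$, with equation $\Phi$ say. Filter by $t=|S- C|\le0.01d$. By B\'ezout's theorem, $f=\Phi g$.

Consider the closed subset where $g$ vanishes on a component of $C$. There $f$ is singular along a subcurve of $C$, which has degree $1$ or $2$ because $f\notin B$. This subset is acyclic, fibre by fibre over $f$, as in Lemma \ref{remove}.

On the rest, $g$ is prime to $\Phi$, so $\Sing f\cap C$ is finite. We may now drop the condition $f\notin B$. Indeed, this adds a closed set of dimension at most $\dim B+2t+O(1)$. That set is negligible, since $B$ has codimension at least $6d-O(1)$ and $k\le3.01d$.

The conditions on $f$ along $C$ say that $g|_C$ is a section of $\cL=\OO_C(d-3)(-S\cap C^{\rm sm})$. They do not involve $p$, so we take $\Gamma^\circ=\Gamma\cap C^{\rm sm}$. The conditions off $C$ are independent on $\Phi^2V_{d-6,2}$. So the forms vanishing on $2S\cup p$ have codimension $r_C+3t+[p\notin C\cup S]$, where $r_C=3d+m-s-\delta$ and $\delta=h^1(\cL)$.

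Apply Lemma \ref{arr} to these spaces and to the subspaces where $g$ vanishes on a subcurve. The same count as before gives the bound \eqref{key} with $\rho=0$. Since $\cL$ has a section that is nonzero on every component, $\delta=h^0(\cL^{-1})$ is zero unless $\cL$ is trivial. If $\cL$ is trivial, then $\delta=1$ and $S$ lies in one fibre of the Abel--Jacobi map. There we may take $\eta=2$, by Lemma \ref{perv} if $c\ge2$ and by Lemma \ref{group} if $c=1$.

So the bound is at least $\beta+t+\gamma$. This suffices unless $C$ is smooth and $t=0$. In that case the top group is $\Sym^{m-1}H^1(C)$, and we gain one degree as in Step 3 above.
\end{proof}

\section{The first unstable classes}

\begin{prop}\label{nonzero}
Let $\epsilon=1$ if $d\equiv1\pmod4$ and $\epsilon=0$ otherwise, and put $k_1=k_0-\epsilon$. Then $R_{k_1}^{\rm cub}$ has nonzero cohomology in dual degree $\beta$.
\end{prop}
\begin{proof}
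No component is full. By \eqref{thresh} we have $S\subseteq C$, and $p\in C- S$ if $\epsilon=1$. Thus $m=k_1$.

Suppose first that $4\nmid d$, so that $m$ is odd. Let $\mathcal E$ be the variety of smooth plane cubics in $\PP^n$, and let $\mathcal H$ be the local system $H^1(C)$ on it. We check that the top local system of Step 3 has a Tate twist of $\Sym^{m-1}\mathcal H$ as a direct summand.
\begin{itemize}
\item If $d\equiv3\pmod 4$, then $Y_C=\uconf_mC$, and we use \eqref{conf}.
\item If $d\equiv2\pmod 4$, we restrict from $\uconf_mC$ to the four fibres. By Lemma \ref{group}, averaging splits this map.
\item If $d\equiv1\pmod 4$, then $Y_C$ is open in $\{(S,p)\mid\OO_C(2S+p)\cong\OO_C(d)\}\cong\uconf_mC$. The complement is a covering of $\uconf_{m-1}(C-0)$ as in Step 3, so it has $\tp\le m$. Hence $H_c^{m+1}(Y_C)$ surjects onto $H_c^{m+1}(\uconf_mC)$. As $d$ is odd, Step 3 shows that the dimensions agree.
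\end{itemize}

In the Leray spectral sequence over $\mathcal E$, the group $H_c^{2b-1}$ of the top local system is neither the source nor the target of a nonzero differential. It has dual degree $\beta$. Up to a twist, it contains the dual of $H^1(\mathcal E;\Sym^{m-1}\mathcal H)$.

The monodromy group of $\mathcal H$ is $\mathrm{SL}_2(\mathbb Z)$, so $H^1(\mathcal M_{1,1};\Sym^{m-1}\mathcal H)$ injects into this $H^1$. By the Eichler--Shimura isomorphism \cite{Z}, it contains a pure Hodge structure of weight $m$ whose $(m,0)$ part is the space of cusp forms of weight $m+1$. This space is nonzero, as $m+1$ is large and even. So the part of $R^{\rm cub}_{k_1}$ over $\mathcal E$ has a nonzero cuspidal subquotient in dual degree $\beta$, of weight at least $m$.

The cohomology of the part over singular cubics has bounded weights. To see this, map it to a base of bounded dimension by recording $C$, $p$, $S\cap\Sigma$ and the class of the points on each component. The spaces $K_C$ have bounded dimension, by Lemma \ref{rank}(2). So it is enough to consider the fibres of the sum map on $\uconf_lG$ and $\uconf_l(G- p)$, for $G=\mathbb G_m$ or $\mathbb G_a$. The former have weight zero by Lemma \ref{group}. So do the latter, by induction on $l$, on separating off the configurations that contain $p$. Therefore the cuspidal subquotient survives in $H_c^*(R^{\rm cub}_{k_1})$.

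Now suppose that $4\mid d$, so that $m=3d/2$. Let $R^\triangle\subseteq R^{\rm cub}_{k_1}$ be the closed subset where $C$ is a triangle whose vertices lie in $S$. Its complement has height at least $\beta$, by the proof of Proposition \ref{cub}. So restriction to $R^\triangle$ is surjective in dual degree $\beta$.

On $R^\triangle$, the sheaf $\cG$ is the direct sum of the sheaves $\OO_\Gamma(d-4-2k_\Gamma)$ on the three sides. An element of $K_C^\circ$ exists only if each $k_\Gamma\ge d/2-1$. As $\sum k_\Gamma=3d/2-3$, equality holds, and $K_C^\circ\cong(\CC^*)^3$. By \eqref{conf}, the top group of the fibre over $C$ is spanned by the product of the top class of $K_C^\circ$ with
$$v_1v_2v_3\cdot y_1y_2y_3\cdot(x_1x_2x_3)^{d/2-2}.$$
Here the $v_i$ are the classes of the vertices. The classes $x_i$ and $y_i$ generate $H_c^1$ and $H^2_c$ of the open sides, and the $x_i$ are oriented by a cyclic order of the vertices.

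Monodromy acts through the permutations of the vertices. A transposition changes the sign of each of $v_1v_2v_3$, $y_1y_2y_3$ and $x_1x_2x_3$. Since $d/2-2$ is even, the class is invariant. Triangles form an irreducible family of dimension $b-3$. So $R^\triangle$ has a nonzero class in degree $2(b-3)+3d/2+6$, and this has dual degree $3nd-2b=\beta$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{m1} and \ref{main}]
Consider the spectral sequence of Proposition \ref{ss} in dual degrees $i\le\beta+1$. By Lemmas \ref{dual} and \ref{remove}, the columns $k\le n+2$ vanish unless $i$ is bounded. By Propositions \ref{reduce}, \ref{cub} and \ref{exc}, the columns $n+2<k\le N$ vanish for $i<\beta$. The columns $k>N$ vanish at $E_\infty$. Hence, for both values of $\epsilon$,
$$H^i(X^\epsilon)=0\qquad\text{for }O(1)<i<\beta .$$
The theorems of Banerjee \cite{B1} and Tommasi \cite{T} recalled in the introduction cover all $i<\frac{d-1}2$. The stable rings vanish above a bounded degree. This proves all the assertions about degrees less than $\beta$.

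Now take $\epsilon$ and $k_1$ as in Proposition \ref{nonzero}. The term of $E_1^{k_1,*}$ of dual degree $\beta$ is nonzero, and we show that it survives. A differential entering it comes from a column $k<k_1$ in dual degree $\beta+1$. These terms are zero, by the emptiness assertion of Proposition \ref{cub}. A differential leaving it lands in dual degree $\beta-1$, and the target is zero if it lies in a column $k\le N$.

In a column $k>N$, the target has weights at most $2D_\epsilon-k-\beta+1\le2D-6nd+O(1)$. By Lemma \ref{dual}, the source has weights at least $2D-3(n+1)d-O(1)$. As $n\ge2$, these differentials vanish too.

Thus $H^\beta(X_{d,n})\ne0$ if $d\not\equiv1\pmod4$, and $H^\beta(X^*_{d,n})\ne0$ if $d\equiv1\pmod4$. The map $X^*_{d,n}\to X_{d,n}$ is smooth and projective, so it is injective on cohomology. Hence $H^\beta(X^*_{d,n})\neq0$ in all cases, whereas the stable ring is zero in degree $\beta$. The statements for $U^*_{d,n}$ and $M^*_{d,n}$ follow from the tensor decompositions recalled after Theorem \ref{main}.
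\end{proof}

\begin{proof}[Proof of Corollary \ref{twisted}]
The Leray spectral sequence of $X^*_{d,n}\to X_{d,n}$ degenerates, by Deligne's theorem on smooth projective morphisms. So
$$H^i(X^*_{d,n})\cong H^{i-n+1}(X_{d,n};\mathcal V)\oplus\bigoplus_{l=0}^{n-1}H^{i-2l}(X_{d,n}).$$
For $i<\beta$, Theorem \ref{main} shows that the last sum already has the dimension of the left side.
\end{proof}

\end{document}
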